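\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\rd}{\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\lm}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Bethe--Sommerfeld conjecture for complex potentials]{The Bethe--Sommerfeld conjecture\\ for complex potentials}
\author{Claude}
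\date{Autonomous unpublished manuscript}
\subjclass{35P05; 35J10, 47A10, 81Q12}
\keywords{Non-self-adjoint operator, periodic potential, spectral gap, spectral free strip, resolvent estimate, Bethe--Sommerfeld conjecture.}

\begin{abstract}
We prove the non-self-adjoint version of the Bethe--Sommerfeld conjecture. If $d\ge2$ and $V$ is a complex periodic potential of Gevrey class on $\R^d$, of any size and with any lattice of periods, then every vertical line $\re z=\lm$ with large $\lm$ meets the spectrum of $-\Delta+V$. Hence there are only finitely many spectral free strips. In dimensions two and three it suffices that $V$ is bounded. For Gevrey potentials we also determine the limiting shape of the non-real spectrum at high energies. As applications, we show that small potentials open no strip at all, and that the spectrum may still have infinitely many gaps along a horizontal line.
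\end{abstract}

\maketitle

\section{Introduction}

For a non-self-adjoint operator, the role of a spectral gap is played by a \emph{spectral free strip}, i.e.\ a vertical strip $(a,b)+\I\R$ in the resolvent set. Cuenin and Tretter \cite{CT} gave conditions under which one, or infinitely many, gaps of a self-adjoint operator survive a non-symmetric perturbation as such strips, and applied them to periodic systems with point couplings. Their results start from existing gaps. They leave open whether a non-symmetric perturbation can create infinitely many strips. The basic test case is
\[
 H=-\Delta+V \quad\text{in } L^2(\R^d),\qquad V \text{ periodic and complex-valued},
\]
which models crystals and optical lattices with gain and loss.

For real $V$ and $d\ge2$, the finiteness of the number of gaps is the Bethe--Sommerfeld conjecture. It was proved in \cite{PSk,DT} for $d=2$, in \cite{Sk,Ka} for $d=3$, in \cite{HM} for $d=4$, and by Parnovski \cite{Pa} for smooth potentials in all dimensions; see \cite{Ve1} for another approach. There are extensions to symmetric perturbations of higher order \cite{PSo} and to quasi-periodic potentials \cite{KPS}, and counterexamples for operators with rough leading coefficients \cite{AGQ}. All this work concerns self-adjoint operators. For complex $V$ and $d=1$ the spectrum consists of analytic arcs \cite{RB}. For $d\ge2$ it is known in special cases, e.g.\ if the Fourier coefficients of $V$ are supported in a half-space \cite{Ve2}. We know of no earlier result on the conjecture for general complex potentials.

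In this paper we prove that, for $d\ge2$, there is a $\lm_0$ with
\begin{equation}\label{BS}
 \sigma(H)\cap\{z\in\C:\re z=\lm\}\ne\varnothing\quad\text{for all }\lm\ge\lm_0 .
\end{equation}
For real $V$ this is the usual conjecture. No smallness, symmetry or sign condition is imposed on $\im V$.

The paper is organized as follows. In Section \ref{sec:2} we prove \eqref{BS} for Gevrey potentials in all dimensions. As in \cite{Ka,Pa,Ve1}, we isolate one non-resonant Bloch eigenvalue and follow it along a short segment. In the self-adjoint case this rests on the fact that an error of norm $\eps$ moves eigenvalues by at most $\eps$. That fact is not available here, because the resonant parts of $H$ are non-normal matrices of unbounded size. We replace it by a subexponential resolvent estimate, valid for most directions of the quasi-momentum. The idea of combining Cartan's estimate with separated clusters of singular sites is Bourgain's \cite{Bo}; it is used with complex angles in \cite{KPS}. Our sorting of clusters by resonant subspaces is related to \cite{Pa}.

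In Section \ref{sec:3} we show that $\sigma(H)-\lm$ converges to a set $\R+\I Y$ as $\lm\to+\infty$, and we compute $Y$ from the directional averages of $V$. For real potentials these averages appear in \cite{ERT,FKT,Ve1}. We pass from approximate to true eigenvalues by the maximum principle, as in \cite{TZ}.

In Section \ref{sec:4} we prove \eqref{BS} for all bounded measurable potentials if $d=2,3$. Here we combine the lattice point argument of Dahlberg and Trubowitz \cite{DT} with a comparison of counting functions by determinants, in the spirit of \cite{MM}. Section \ref{sec:5} contains two applications.

We use the following notation. The lattice of periods is $\Gamma$, its dual is $\Lambda=\{n\in\R^d: n\cdot\Gamma\subset2\pi\Z\}$, and $V(x)=\sum_{n\in\Lambda}v_n\e^{\I n\cdot x}$. The dot product is bilinear, also on $\C^d$, and $\zeta^2:=\zeta\cdot\zeta$. The Floquet operators in $\ell^2(\Lambda)$ are $H(\xi)=H_0(\xi)+\cV$, where
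\[
 (H_0(\xi)u)_n=(\xi+n)^2u_n,\qquad (\cV u)_n=\sum_{m\in\Lambda}v_{n-m}u_m .
\]
They have compact resolvent, and $\sigma(H)=\bigcup_{\xi\in\R^d}\sigma(H(\xi))$, see \cite{Ku}. By $\cN(\lm,\xi)$ and $\cN_0(\lm,\xi)$ we denote the numbers of eigenvalues $z$ of $H(\xi)$ and $H_0(\xi)$ with $\re z<\lm$, counted with algebraic multiplicity. The ordered real parts of the eigenvalues are continuous and periodic in $\xi$. Hence $\re\sigma(H)$ is a locally finite union of closed intervals, so that \eqref{BS} leaves only finitely many maximal spectral free strips. Moreover,
\begin{equation}\label{const}
 \lm\notin\re\sigma(H)\quad\Longrightarrow\quad \cN(\lm,\xi)\text{ does not depend on }\xi .
\end{equation}

\section{Spectral free strips in arbitrary dimension}\label{sec:2}

In this section and the next we assume that, for some $\al\in(0,1]$,
\begin{equation}\label{gevrey}
 \|V\|_\al:=\sum_{n\in\Lambda}|v_n|\,\e^{|n|^\al}<\infty .
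\end{equation}
This holds whenever $V$ belongs to some Gevrey class. It covers all analytic potentials and allows for potentials that vanish on open sets.

\begin{theorem}\label{main}
Let $d\ge2$ and let $V$ be a complex periodic potential with \eqref{gevrey}. Then, for every $\lm\ge\lm_0$, there exists $z\in\sigma(H)$ such that
\[
 \re z=\lm,\qquad |\im z-\im v_0|\le C\lm^{-3/8}.
\]
Here $\lm_0$ and $C$ depend only on $\Gamma$, $\al$ and an upper bound for $\|V\|_\al$.
\end{theorem}

The proof needs three lemmas. Fix $W\ge1+\|V\|_\al$ and put $w_n:=\e^{|n|^\al}$. Constants may depend on $\Gamma,\al,W$, and $\lm$ is always large in terms of these data. Since $w_{n+m}\le w_nw_m$, we have $\|w\cV u\|_1\le W\|wu\|_1$. Thus, for finitely supported~$u$,
\begin{gather}
 2W|u_n|\le|(\cV u)_n|\ \text{ for all } n\notin S\quad\Longrightarrow\quad\|wu\|_1\le2\sum_{n\in S}w_n|u_n|,\label{absorb}\\
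 \sum_{|n|>r}|(\cV u)_n|\le W\e^{-r^\al}\|wu\|_1 .\label{tail}
\end{gather}
The same holds for the transpose $\cV^{\mathsf T}$. We use the scales
\[
 N:=\lm^{1/2},\qquad L:=N^{1/(8d)},\qquad B:=L^{1/2},
\]
and $B_0<B_1<\dots<B_{d+1}:=B$, defined by $B_{j+1}^\al=B_j^{(d+2)^2}$. All of them are positive powers of $N$.

\begin{lemma}\label{cluster}
For every $x\in\R^d$ there exists $j\in\{0,\dots,d\}$ such that
\[
 S:=\big\{m\in\Lambda:\ |m|\le B_{j+1},\ \big||x+m|^2-|x|^2\big|\le65W\big\}
\]
is contained in the ball $|m|\le B_j^{d+2}$.
\end{lemma}

\begin{proof}
Let $E_j$ be the span of all $m\in\Lambda$ with $|m|\le B_j$ and $||x+m|^2-|x|^2|\le65W$. The $d+2$ subspaces $E_0\subset\dots\subset E_{d+1}$ cannot all be different, so $E:=E_j=E_{j+1}$ for some $j\le d$. The case $E=\{0\}$ is trivial. Otherwise $E$ has a basis $m_1,\dots,m_r\in\Lambda$ with $|m_i|\le B_j$ and $|x\cdot m_i|\le B_j^2$. The product $m_1\wedge\dots\wedge m_r$ is a non-zero element of the lattice $\bigwedge^r\Lambda$, so its norm is bounded below. Hence the dual basis of $E$ consists of vectors of length at most $CB_j^{r-1}$, and the orthogonal projection $x_E$ of $x$ satisfies $|x_E|\le CB_j^{d+1}$. Every $m\in S$ lies in $E$. Therefore $|m|^2\le65W+2|x_E||m|$, which yields the claim.
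\end{proof}

We use Cartan's estimate in the following form \cite[Chapter I, Theorem 11]{Le}. If $f$ is holomorphic for $|t-t_0|\le2\e R$, $f(t_0)=1$ and $0<\eta<1$, then
\begin{equation}\label{cartan}
 \log|f(t)|\ge-\Big(2+\log\frac{3\e}{2\eta}\Big)\log\max_{|t'-t_0|=2\e R}|f(t')|
\end{equation}
for $|t-t_0|\le R$, outside a family of discs whose radii have sum at most $4\eta R$.

A family $(D_m)_{m\in\Lambda,\,|m|\le B}$ of complex numbers is called \emph{tame} if
\begin{equation}\label{tame}
 |u_0|\le\e^{B^\al}\max_{|m|\le B}\big|D_mu_m+(\cV u)_m\big|+\tfrac12\|u\|_\infty,\qquad u\in\ell^\infty(\Lambda).
\end{equation}

\begin{lemma}\label{local}
Let $x\in\R^d$ and let $D_m(t)$, $|m|\le B$, be holomorphic for $|t|<60W$ with
\[
 \big|D_m(t)-(|x+m|^2-|x|^2)-t\big|\le3W .
\]
Then $(D_m(t))$ is tame for all $|t|\le5W$ outside a family of discs whose radii have sum at most $40W\e^{-B_0}$.
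\end{lemma}

\begin{proof}
Take $j$ and $S$ from Lemma \ref{cluster}. Then $0\in S$ and $s:=\#S\le CB_j^{d(d+2)}$. Let $A(t)$ be the matrix $\operatorname{diag}(D_m(t))+\cV$ on $Q:=\{m\in\Lambda:|m|\le B_{j+1}\}$. We have $|D_m(t)|\le128W$ on $S$ and $|D_m(t)|\ge2W$ on $S':=Q\setminus S$. Hence the block $A_{S'S'}$ has an inverse of norm at most $1/W$. The Schur complement
\[
 M(t):=A_{SS}-A_{SS'}A_{S'S'}^{-1}A_{S'S}
\]
is thus holomorphic, with $\|M(t)\|\le130W$.

At $t_0:=5\I W$ we have $\im D_m\ge2W$ for all $m$, so $\|A(t_0)^{-1}\|\le1$. Since $M^{-1}$ is a block of $A^{-1}$, it follows that $|\det M(t_0)|\ge1$. We apply \eqref{cartan} to $\det M(t)/\det M(t_0)$, with $R=10W$ and $\eta=\e^{-B_0}$. For $|t|\le5W$ outside the exceptional discs we get $|\det M(t)|\ge(130W)^{-(B_0+4)s}$, and so
\[
 \|M(t)^{-1}\|\le\frac{\|M(t)\|^{s-1}}{|\det M(t)|}\le\exp\big(CB_j^{(d+1)^2}\big).
\]
For such $t$ let $g$ be the row of $A(t)^{-1}$ with index $0$, extended by zero to $\Lambda$. Then $D_mg_m+(\cV^{\mathsf T}g)_m=\delta_{m0}$ on $Q$, and $g|_S$ is a row of $M(t)^{-1}$. By \eqref{absorb},
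\[
 \|wg\|_1\le2s\exp\big(B_j^{d+2}\big)\|M(t)^{-1}\|\le\exp\big(\tfrac12B_{j+1}^\al\big).
\]
Finally,
\[
 u_0=\sum_{m\in Q}g_m\big(D_mu_m+(\cV u)_m\big)-\sum_{m\notin Q}(\cV^{\mathsf T}g)_mu_m .
\]
By \eqref{tail} the last sum has modulus at most $W\exp(-\frac12B_{j+1}^\al)\|u\|_\infty$. This proves \eqref{tame}.
\end{proof}

Given $\xi\in\R^d$ and $z\in\C$, put $D_n:=|\xi+n|^2-z$. We call a site $n\in\Lambda$ \emph{singular} if $|D_n|\le2W$, and \emph{tame} if the family $(D_{n+m})_{|m|\le B}$ is tame.

\begin{lemma}\label{global}
Let $|z|\le2N^2$, let $\Lambda'\subset\Lambda$, and let $H'(\xi)$ be the compression of $H(\xi)$ to $\ell^2(\Lambda')$. Suppose that every singular $n\in\Lambda'$ is tame and has distance greater than $B$ from $\Lambda\setminus\Lambda'$. Then $H'(\xi)-z$ is invertible and
\[
 \|(H'(\xi)-z)^{-1}\|\le\e^{2B^\al}.
\]
\end{lemma}

\begin{proof}
Let $f=(H'(\xi)-z)u$ and extend $u$ by zero. At non-singular sites $n\in\Lambda'$,
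\begin{equation}\label{regular}
 2W|u_n|\le|f_n|+|(\cV u)_n| .
\end{equation}
At singular sites we use \eqref{tame}, translated by $n$. In both cases we obtain $|u_n|\le\e^{B^\al}\|f\|_\infty+\frac12\|u\|_\infty$, whence $\|u\|_\infty\le2\e^{B^\al}\|f\|_2$. There are at most $CN^d$ singular sites, so \eqref{regular} gives
\[
 \|u\|_2\le CN^{d/2}\|u\|_\infty+\|f\|_2\le\e^{2B^\al}\|f\|_2 .
\]
Since $H'(\xi)$ has compact resolvent, this proves the claim.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
We may assume that $v_0=0$. From now on $H'(\xi)$ is the compression to $\Lambda'=\Lambda\setminus\{0\}$, and $a:=(v_{-n})_{n\ne0}$, $b:=(v_n)_{n\ne0}$. If $H'(\xi)-z$ is invertible, then $z\in\sigma(H(\xi))$ if and only if
\[
 F(\xi,z):=\xi^2-z-a\cdot(H'(\xi)-z)^{-1}b
\]
vanishes.

\emph{Step 1: a truncated eigenvalue.} The set
\[
 \Omega:=\{\omega\in\mathbb S^{d-1}:|\omega\cdot n|\ge N^{-1/4}\text{ for all }n\in\Lambda,\ 0<|n|\le L\}
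\]
has a complement of measure at most $CL^dN^{-1/4}=CN^{-1/8}$. Let $Z\subset\C^d$ be the union of the open balls of radius $3$ about the points $N\omega$, $\omega\in\Omega$. For $\zeta\in Z$ and $|z-\zeta^2|\le1$ we have
\begin{equation}\label{nonres}
 |(\zeta+n)^2-z|\ge N^{3/4},\qquad 0<|n|\le L .
\end{equation}
Hence there is a unique vector $q=q(\zeta,z)$, supported on $0<|n|\le L$, which solves $(H'(\zeta)-z)q=b$ at these sites. It is holomorphic in $(\zeta,z)$, and $\|wq\|_1\le CN^{-3/4}$. Put
\[
 F_L(\zeta,z):=\zeta^2-z-a\cdot q(\zeta,z).
\]
By Rouch\'e's theorem, $F_L(\zeta,\cdot)$ has exactly one zero $\mu(\zeta)=\zeta^2+h(\zeta)$ in $|z-\zeta^2|<1$. The function $h$ is holomorphic on $Z$ with $|h|\le CN^{-3/4}$. Cauchy's estimate for $a\cdot q$ gives
\begin{equation}\label{simple}
 |F_L(\zeta,z)|\ge\tfrac12|z-\mu(\zeta)|,\qquad|z-\zeta^2|\le\tfrac12 .
\end{equation}

\emph{Step 2: the surface $\re\mu=\lm$.} The function $h_1(\zeta):=\frac12\big(h(\zeta)+\overline{h(\bar\zeta)}\big)$ is holomorphic on $Z$ and equals $\re h$ at real points. Let $\omega\in\C^d$ satisfy $\omega^2=1$ and $\dist(\omega,\Omega)<1/N$. By Rouch\'e's theorem, the equation $\rho^2+h_1(\rho\omega)=N^2$ has exactly one solution $\rho(\omega)$ in $|\rho-N|<\frac12$. It is holomorphic in $\omega$, real for real $\omega$, and equal to $N+O(N^{-7/4})$. We set
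\[
 \xi(\omega):=\rho(\omega)\omega,\qquad z(\omega):=\mu(\xi(\omega)),\qquad D_n(\omega):=(\xi(\omega)+n)^2-z(\omega).
\]
Then $\re z(\omega)=\lm$ for $\omega\in\Omega$. For all $\omega$ under consideration, real or not,
\begin{equation}\label{Dn}
 D_n(\omega)=2N\omega\cdot n+|n|^2+O(N^{-3/4}),\qquad|n|\le4N .
\end{equation}
For $\omega\in\Omega$ we call a site singular or tame if it is so for $(\xi(\omega),z(\omega))$. By \eqref{nonres}, a singular site $n\ne0$ satisfies $L<|n|\le3N$. In the next two steps we show that, for most $\omega\in\Omega$, all these sites are tame. By $n^\perp$ we denote the component of $n$ orthogonal to $\omega$.

\emph{Step 3: sites with $|n^\perp|<L/2$.} Let $n=\tau\omega+n^\perp\ne0$ be a singular site of this kind. Then $|\tau|\ge L/2$, and \eqref{Dn} gives $|\tau|\,|\tau+2N|\le L^2$. Thus $|\tau+2N|\le2L$, so $|\tau|\ge N$, and so $|\tau+2N|\le L^2/N$. It follows that
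\[
 \big||n|-2N\big|\le\frac{2L^2}N,\qquad\Big|\omega+\frac n{|n|}\Big|\le\frac{CL}N .
\]
Landau's theorem \cite{La} states that $\#\{n\in\Lambda:|n|\le r\}=c_\Lambda r^d+O(r^{d-2+2/(d+1)})$. Hence at most $CN^{d-4/3}$ lattice points satisfy the first inequality. By the second inequality, the set of $\omega\in\Omega$ that have such a singular site has measure at most $CN^{d-4/3}(L/N)^{d-1}\le CN^{-1/8}$.

\emph{Step 4: sites with $|n^\perp|\ge L/2$.} Fix $n$ with $L<|n|\le3N$ and a unit vector $e\perp n$. Consider the meridian $\omega(\theta):=\cos\theta\,n/|n|+\sin\theta\,e$. Let $\Theta$ be the set of $\theta\in(0,\pi)$ such that $\omega(\theta)\in\Omega$, $n$ is singular, and $|n|\sin\theta\ge L/2$. Suppose that $\theta_*\in\Theta$, write $\omega_*:=\omega(\theta_*)$, and substitute
\[
 \theta=\theta_*+t/\beta,\qquad\beta:=-2N|n|\sin\theta_*,\qquad|\beta|\ge NL .
\]
For complex $|t|<60W$ we have $|\omega(\theta)-\omega_*|\le C/(NL)$, so Step 2 applies to $\omega(\theta)$. By Taylor's formula,
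\begin{equation}\label{taylor}
 2N|n|(\cos\theta-\cos\theta_*)=t+O(N^2|\theta-\theta_*|^2).
\end{equation}
Together with \eqref{Dn} this yields
\[
 D_{n+m}(\omega(\theta))=D_{n+m}(\omega_*)+t+O(B/L),\qquad|m|\le B .
\]
With $x:=\xi(\omega_*)+n$ we have $D_{n+m}(\omega_*)=|x+m|^2-|x|^2+D_n(\omega_*)$, and $|D_n(\omega_*)|\le2W$. So these functions of $t$ satisfy the assumptions of Lemma \ref{local}.

Every $\theta\in\Theta$ corresponds to a real $t$ with $|t|\le5W$. Indeed, by \eqref{Dn} the left-hand side of \eqref{taylor} has modulus at most $4W+o(1)$. Since the sine is concave on $(0,\pi)$, this modulus is also at least $NL|\theta-\theta_*|$. So the remainder in \eqref{taylor} is $O(L^{-2})$, and $|t|\le4W+o(1)$.

By Lemma \ref{local}, the set of $\theta\in\Theta$ for which $n$ is not tame has measure at most $\e^{-B_0}$. We integrate over $e$ and sum over $n$. This excludes a set of directions $\omega$ of measure at most $CN^d\e^{-B_0}\le CN^{-1/8}$.

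\emph{Step 5: the true eigenvalue.} By Steps 3 and 4 there is an $\omega\in\Omega$ for which all singular sites $n\ne0$ are tame. Put $\xi:=\xi(\omega)$ and $z_*:=z(\omega)$. As $L>B$, Lemma \ref{global} gives $\|(H'(\xi)-z_*)^{-1}\|\le\e^{2B^\al}$. Let
\[
 \delta:=\e^{-3B^\al},\qquad\xi_s:=\xi+s\omega,\quad s\in[-\delta,\delta],\qquad|z-z_*|\le5N\delta .
\]
Passing from $(\xi,z_*)$ to $(\xi_s,z)$ changes $D_n$ by at most $CN\delta(1+|D_n|)$. Moreover, $\|\operatorname{diag}(D_n)(H'(\xi)-z_*)^{-1}\|\le1+W\e^{2B^\al}$. Hence a Neumann series gives
\[
 \|(H'(\xi_s)-z)^{-1}\|\le2\e^{2B^\al}.
\]
The vector $(H'(\xi_s)-z)q(\xi_s,z)-b$ is supported in $|n|>L$, where it equals $\cV q-b$. By \eqref{gevrey} and \eqref{tail} its norm is at most $C\e^{-L^\al}$. Since $L=B^2$, we obtain
\[
 |F(\xi_s,z)-F_L(\xi_s,z)|\le C\e^{2B^\al-L^\al}\le\delta^2 .
\]
Cauchy's estimate for $h$ shows that $|\mu(\xi_s)-z_*-2Ns|\le\delta$. By \eqref{simple}, we thus have $|F_L(\xi_s,z)|\ge N\delta$ on the circle $|z-z_*|=5N\delta$. So $F(\xi_s,\cdot)$ has exactly one zero $z_s$ inside this circle. It depends continuously on $s$, and $|z_s-\mu(\xi_s)|\le2\delta^2$ by \eqref{simple}. Consequently,
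\[
 \re z_{-\delta}<\lm<\re z_\delta ,
\]
and $\re z_s=\lm$ for some $s$. Finally, $z_s\in\sigma(H(\xi_s))\subset\sigma(H)$ and $|\im z_s|\le|h(\xi)|+5N\delta\le CN^{-3/4}$.
\end{proof}

\begin{remark}
i) The proof gives more. For all directions $\omega$ outside a set of measure $O(\lm^{-1/16})$, there is a $\xi\in\R\omega$ such that $H(\xi)$ has a simple eigenvalue with real part~$\lm$.

ii) Condition \eqref{gevrey} is needed to beat the exponential bound for $M(t)^{-1}$ in Lemma \ref{local}. For real $V$ smoothness is enough \cite{Pa}. We do not know whether \eqref{BS} holds for all complex $C^\infty$ potentials if $d\ge4$.
\end{remark}

\section{The non-real spectrum at high energies}\label{sec:3}

In this section we determine the heights at which $H$ has spectrum far to the right. A subspace $E\subset\R^d$ is \emph{rational} if it is spanned by vectors of $\Lambda$. The average of $V$ over the directions orthogonal to $E$ is $V_E=\sum_{n\in\Lambda\cap E}v_n\e^{\I n\cdot x}$. Let $H_E=-\Delta+V_E$ in $L^2(E)$, with Floquet operators $H_E(\kappa)$, $\kappa\in E$, in $\ell^2(\Lambda\cap E)$. For $E=\{0\}$, $H_E$ is the number $v_0$. We define
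\[
 Y:=\bigcup\big\{\im\sigma(H_E):\ E\text{ rational},\ E\ne\R^d\big\}.
\]

\begin{theorem}\label{shape}
Let $d\ge2$ and let $V$ satisfy \eqref{gevrey}.
\begin{enumerate}
\item[{\rm i)}] If $y\in Y$, then $\dist(\lm+\I y,\sigma(H))\to0$ as $\lm\to+\infty$.
\item[{\rm ii)}] If $z_j\in\sigma(H)$, $\re z_j\to\infty$ and $\im z_j\to y$, then $y\in Y$.
\end{enumerate}
In particular, $Y$ is compact and $\sigma(H)-\lm$ converges locally to $\R+\I Y$.
\end{theorem}

\begin{proof}
i) Let $y=\im\nu$ with $\nu\in\sigma(H_E(\kappa))$; constants may now also depend on $E,\kappa,\nu$. The projection of $\Lambda$ to $E^\perp$ is discrete. As in Step 1 above, there is therefore a unit vector $\omega\in E^\perp$ with $|\omega\cdot n|\ge N^{-1/4}$ for all $n\in\Lambda\setminus E$, $|n|\le L$. (If $\dim E^\perp=1$, either unit vector will do.) Put $\rho:=(\lm-\re\nu)^{1/2}$ and $\xi:=\kappa+\rho\omega$. Then $|\xi+n|^2-\rho^2$ equals $|\kappa+n|^2$ for $n\in\Lambda\cap E$, and has modulus at least $N^{3/4}$ for all other $n$ with $|n|\le L$.

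Let $H_L(\xi)$ be the compression of $H(\xi)$ to $|n|\le L$. If resolvents are extended by zero, then
\[
 (H_L(\xi)-\rho^2-2\I W)^{-1}\longrightarrow(H_E(\kappa)-2\I W)^{-1}\quad\text{in norm},\qquad\lm\to\infty .
\]
This is clear for the diagonal parts, and follows in general from the Neumann series in $\cV$. Hence $H_L(\xi)$ has an eigenvalue $z_*=\rho^2+\nu+o(1)=\lm+\I y+o(1)$. Let $\varphi$ be a normalized eigenvector. The sites $|n|\le L$ that are singular for $(\xi,z_*)$ lie in a fixed bounded set. So \eqref{absorb} and \eqref{tail} give
\begin{equation}\label{quasi}
 \|(H(\xi)-z_*)\varphi\|\le C\e^{-L^\al}.
\end{equation}

For each of the at most $CN^d$ sites $n$ with $||\xi+n|^2-z_*|\le3W$, apply Lemma \ref{local} with $x=\xi+n$ and $D_m(t)=|x+m|^2-z_*+t$. The radii of all exceptional discs have sum at most $CN^d\e^{-B_0}$. Hence some circle $|t|=r$ with $1/N\le r\le2/N$ meets none of them. By Lemma \ref{global} with $\Lambda'=\Lambda$, we have $\|(H(\xi)-z)^{-1}\|\le\e^{2B^\al}$ for $|z-z_*|=r$. If $H(\xi)$ had no eigenvalue inside this circle, the maximum principle would give the same bound at $z_*$, contradicting \eqref{quasi}. Thus $\dist(z_*,\sigma(H))\le2/N$.

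ii) Let $H(\xi_j)u^j=z_ju^j$. After translating $\xi_j$ by a vector of $\Lambda$, we may assume that $u^j_0=\|u^j\|_\infty=1$. Then $|z_j-|\xi_j|^2|\le W$, so $|\xi_j|\to\infty$. Passing to a subsequence, we may assume that $u^j\to u$ pointwise, that $z_j-|\xi_j|^2\to\nu$, and that $\xi_j\cdot n$ converges in $[-\infty,\infty]$ for each $n\in\Lambda$. Note that $\im\nu=y$.

Let $E$ be the span of those $n$ for which the last limit is finite. The projections of $\xi_j$ to $E$ converge to some $\kappa\in E$, and so $E\ne\R^d$. In the limit, the eigenvalue equation gives $u_n=0$ for $n\notin E$ and
\[
 \big(|\kappa+n|^2-|\kappa|^2-\nu\big)u_n+\sum_{m\in\Lambda\cap E}v_{n-m}u_m=0,\qquad n\in\Lambda\cap E .
\]
Put $\tilde w_n:=\min\{w_n,T\}$ with $T\ge1$, so that $\tilde w_n\le w_{n-m}\tilde w_m$. The equation shows that $\tilde w_n|u_n|\le\frac12\|\tilde wu\|_\infty$ outside a finite set that does not depend on $T$. Letting $T\to\infty$, we find that $wu$ is bounded. Since $u_0=1$, $u$ is an eigenvector of $H_E(\kappa)$ with eigenvalue $\nu+|\kappa|^2$. Hence $y\in Y$.
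\end{proof}

\begin{remark}
For $d=2$, the set $Y$ is determined by one-dimensional Hill operators. In any dimension $d\ge2$, if one directional Hill operator has a spectral arc that is not horizontal, then $Y$ contains an interval. In this case $\sigma(H)$ becomes dense in a whole half-strip as $\re z\to\infty$.
\end{remark}

\section{Bounded potentials in dimensions two and three}\label{sec:4}

In this section we drop all smoothness assumptions. This admits, for example, piecewise constant gain and loss.

\begin{theorem}\label{bounded}
Let $d\in\{2,3\}$ and let $V\in L^\infty(\R^d)$ be a complex periodic potential. Then \eqref{BS} holds, and $\lm_0$ depends only on $\Gamma$ and an upper bound for $\|V\|_\infty$.
\end{theorem}

\begin{proof}
We may assume that $v_0=0$. Fix $W\ge1+\|V\|_\infty$, put $N:=\lm^{1/2}$, and write $\langle\,\cdot\,\rangle$ for the integral in $\xi$ over a cell of $\Lambda$. Since $d\le3$, the operator
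\[
 K(\xi,z):=(H_0(\xi)-z)^{-1/2}\,\cV\,(H_0(\xi)-z)^{-1/2},\qquad z\notin\sigma(H_0(\xi)),
\]
is Hilbert--Schmidt; any choice of square roots will do. Let $\Phi:=\det_2(I+K)$. As $K$ has zero diagonal, $\Phi$ is the limit of the quotients of the characteristic polynomials of finite truncations of $H(\xi)$ and $H_0(\xi)$. So $\Phi$ is meromorphic in $z$, and its order at $z$ is the algebraic multiplicity of $z$ for $H(\xi)$ minus that for $H_0(\xi)$. We recall from \cite[Chapter 9]{Si} that
\begin{equation}\label{det}
 \log|\Phi|\le\|K\|_2^2,\qquad\text{and}\qquad|\log\Phi|\le\|K\|_2^2\ \text{ if }\|K\|\le\tfrac12,
\end{equation}
where $\log\Phi$ is given by the trace series. The condition $\|K\|\le\frac12$ holds whenever $\dist(z,[0,\infty))\ge2W$.

\emph{Step 1: the Hilbert--Schmidt norm.} Let $z=x+\I y$ with $|x-\lm|\le5W$ and $0<|y|\le10W$. We claim that
\begin{equation}\label{HS}
 \langle\|K\|_2^2\rangle\le C\eps|y|^{-2/3},\qquad\eps:=N^{d-5/2}\log N .
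\end{equation}
Indeed,
\[
 \langle\|K\|_2^2\rangle=\sum_{n\ne0}|v_n|^2\int_{\R^d}\frac{\rd\xi}{\big||\xi|^2-z\big|\,\big||\xi+n|^2-z\big|},
\]
and $\sum|v_n|^2\le W^2$. By symmetry it suffices to integrate over $|\xi|\le|\xi+n|$. The region $|\xi|\ge2N$ then contributes $O(N^{d-4})$. For real $p$ and $p',\tau>0$, the set $\{\omega\in\mathbb S^{d-1}:|p+p'\omega_1|\le\tau\}$ has measure at most $C(\tau/p')^{1/2}$. Hence the integral of $||r\omega+n|^2-z|^{-1}$ over $\omega\in\mathbb S^{d-1}$ is at most $C(r|y|)^{-1/2}$, uniformly in $n\ne0$. So the region $|\xi|\le2N$ contributes at most
\[
 C|y|^{-1/2}\int_0^{2N}\frac{r^{d-3/2}\,\rd r}{|r^2-z|}\le CN^{d-5/2}|y|^{-1/2}\log\frac N{|y|},
\]
and \eqref{HS} follows.

\emph{Step 2: the logarithm of the determinant.} The function $\psi:=\log|\Phi|$ is subharmonic in $z$ off the real axis. For $0<y\le2W$ consider the half-disc
\[
 G:=\{z:|z-\lm-\I y|<4W,\ \im z>y\}
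\]
and the point $z_0:=\lm+\I(y+2W)\in G$. The harmonic measure of $z_0$ has a density that is bounded above on $\partial G$, and bounded below on the part $|\re z-\lm|\le1$ of the diameter. These bounds depend only on $W$. The sub-mean value inequality and \eqref{det} thus give
\[
 \int_{\lm-1}^{\lm+1}|\psi(x+\I y)|\,\rd x\le C\int_{\partial G}\|K\|_2^2\,|\rd z|+C\|K(\xi,z_0)\|_2^2 .
\]
The lower half-plane is treated in the same way. By \eqref{HS},
\begin{equation}\label{L1}
 \Big\langle\int_{\lm-1}^{\lm+1}\int_{-2W}^{2W}|\psi(x+\I y)|\,\rd y\,\rd x\Big\rangle\le C\eps .
\end{equation}

\emph{Step 3: the counting functions.} We apply the argument principle to the rectangle $[-2W,x]+\I[-2W,2W]$. On all sides but the right one we have $\|K\|\le\frac12$, and on the right side $\partial_y\arg\Phi=\partial_x\psi$. Hence, for almost all $x$ near $\lm$,
\begin{align*}
 2\pi(\cN-\cN_0)(x,\xi)={}&\frac{\rd}{\rd x}\int_{-2W}^{2W}\psi(x+\I y)\,\rd y\\
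 &-\im\log\Phi(\xi,x+2\I W)+\im\log\Phi(\xi,x-2\I W).
\end{align*}
The integral is locally Lipschitz in $x$, because $\psi$ has only logarithmic singularities. Let $\eta:=N^{-1/6}$. Choose smooth $\chi_\pm\ge0$ with integral $1$ and $|\chi_\pm'|\le C\eta^{-2}$, supported between $\lm$ and $\lm\pm\eta$. Integrating by parts and using \eqref{det}, \eqref{HS} and \eqref{L1}, we obtain
\[
 \langle|J_\pm|\rangle\le C\eps\eta^{-2},\qquad J_\pm(\xi):=\int\chi_\pm(x)(\cN-\cN_0)(x,\xi)\,\rd x .
\]

\emph{Step 4: the contradiction.} Suppose that $\lm\notin\re\sigma(H)$. By \eqref{const}, $\cN(\lm,\xi)$ is a constant $k$. Both counting functions are monotone in $x$, so
\[
 |k-\cN_0(\lm,\xi)|\le|J_+|+|J_-|+\cN_0(\lm+\eta,\xi)-\cN_0(\lm-\eta,\xi).
\]
The integral of the last difference is the volume of a spherical shell. Therefore
\begin{equation}\label{upper}
 \langle|k-\cN_0(\lm,\cdot)|\rangle\le C(\eps\eta^{-2}+\eta N^{d-2})\le CN^{d-13/6}\log N=o(N^{(d-1)/2}).
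\end{equation}
On the other hand, for fixed $\gamma\in\Gamma\setminus\{0\}$ and some $c_\gamma>0$,
\begin{align*}
 \big\langle(\cN_0(\lm,\xi)-k)\e^{\I\gamma\cdot\xi}\big\rangle&=\int_{|\xi|<N}\e^{\I\gamma\cdot\xi}\,\rd\xi\\
 &=c_\gamma N^{\frac{d-1}2}\Big(\cos\big(N|\gamma|-\tfrac{(d+1)\pi}4\big)+O(N^{-1})\Big).
\end{align*}
For $d=2,3$ the cosines belonging to $\gamma$ and $2\gamma$ are periodic functions of $N$ without a common zero. So one of these two Fourier coefficients has modulus at least $cN^{(d-1)/2}$ with $c>0$. For large $N$ this contradicts \eqref{upper}.
\end{proof}

\section{Applications}\label{sec:5}

We conclude with a consequence for all energies, and with an example that shows what happens on horizontal lines.

\subsection{Small potentials}

Since $\lm_0$ is uniform in $V$, weak gain and loss cannot open any spectral free strip.

\begin{corollary}
Let $d\ge2$. There exists $\eps_0=\eps_0(\Gamma,\al)>0$ such that $\re\sigma(H)$ is a closed half-line whenever $\|V\|_\al\le\eps_0$. If $d=2,3$, it suffices that $\|V\|_\infty\le\eps_0$.
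\end{corollary}

\begin{proof}
Take $\lm_0$ from Theorem \ref{main} or Theorem \ref{bounded} for potentials of norm at most~$1$. Fix $\xi_0\notin\Lambda$ and put $\delta:=\frac12\dist(\xi_0,\Lambda)^2$. If $\|V\|_\infty<\delta$, then $\cN(\delta,\xi_0)=0$. By \eqref{const}, a line $\re z=\lm\le\delta$ that misses $\sigma(H)$ therefore lies to the left of the whole spectrum.

Now let $\mu\in[\delta,\lm_0]$. Since $d\ge2$, there are points that lie on exactly one of the spheres $|\xi+n|^2=\mu$. Near such a point we find $\xi',\xi''$ that lie on none of them and satisfy $\cN_0(\mu,\xi')\ne\cN_0(\mu,\xi'')$. Then $\cN(\lm,\xi')\ne\cN(\lm,\xi'')$ if $|\lm-\mu|$ and $\|V\|_\infty$ are small, and $\lm\in\re\sigma(H)$ by \eqref{const}. Compactness of $[\delta,\lm_0]$ finishes the proof.
\end{proof}

\subsection{A planar lattice with gain and loss}

In Theorem \ref{shape} i) the distance need not vanish for all large $\lm$.

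\begin{example}
Let $d=2$ and $V(x)=2\beta\e^{\I\pi/4}\cos x_1+2\cos x_2$ with small $\beta>0$. Then there exists $y\in Y$ such that $\sigma(H)$ has infinitely many gaps on the line $\R+\I y$, although it meets every vertical line far to the right.
\end{example}

\begin{proof}
We have $\sigma(H)=\sigma_1+\sigma_2$, where $\sigma_1$, $\sigma_2$ are the spectra of the two Mathieu operators. The set $\sigma_2$ is real and has infinitely many gaps \cite{In}. It suffices to show that $\im z$ attains its maximum $y$ on $\sigma_1$ at a single point $z_1$, because then $\sigma(H)\cap(\R+\I y)=z_1+\sigma_2$.

The Floquet operators of the first factor are tridiagonal, with diagonal $(\kappa+n)^2$, $n\in\Z$, and off-diagonal entries $\beta\e^{\I\pi/4}$. By symmetry we may take $\kappa\in[0,\frac12]$. For an eigenvalue $z$, form the Schur complement onto the sites with $|(\kappa+n)^2-z|\le\frac1{10}$. If no two of them are adjacent, it is diagonal up to $O(\beta^2)$, and $\im z=O(\beta^2)$. Otherwise these sites are $-1$ and $0$. Writing $\kappa=\frac12-\beta s$, we then get
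\[
 z=\tfrac14+\beta^2s^2\pm\beta\sqrt{s^2+\I}+O(\beta^2).
\]
The function $\im\sqrt{s^2+\I}$ is positive, decreases strictly in $|s|$, and has a non-degenerate maximum at $s=0$. For $|s|\le1$ the eigenvalue with the plus sign is simple, and $(z-\frac14)/\beta$ is analytic in $(s,\beta)$, also at $\beta=0$. It is even in $s$ by the symmetry $\kappa\mapsto1-\kappa$. So, for small $\beta$, the maximum of $\im z$ is attained only on this branch at $s=0$.
\end{proof}

\end{document}
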